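\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\tor}{\tau^{(2)}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\tr}{\operatorname{tr}}

\title[Fiberedness, entropy, and guts]{Fiberedness, entropy, and guts from the $L^2$--Alexander torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

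\begin{document}

\begin{abstract}
For a hyperbolic $3$-manifold $N$ and a real first cohomology class $\phi$, the normalized full $L^2$--Alexander torsion is at least $\max\{1,t\}^{x_N(\phi)}$. We show that equality holds at $t$ if and only if $\phi$ is fibered and $|\log t|$ is at least half of its entropy. The result extends to irreducible $3$-manifolds with empty or incompressible toral boundary. It follows that the torsion of a knot determines whether the knot is fibered and, if so, the entropy of its monodromy. This confirms two conjectures of Dubois, Friedl, and L\"uck. We also show that, for hyperbolic $N$, the leading coefficient exceeds $1$ exactly when the guts of $\phi$ have positive volume. This addresses a question of Y.~Liu.
\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a connected, orientable, irreducible, compact $3$-manifold with infinite fundamental group, whose boundary is empty or consists of incompressible tori. To each $\phi\in H^1(N;\R)$, Dubois, Friedl, and L\"uck \cite{DFL-torsion} attach a function $\tor(N,\phi)$ on $\R_+$, the \emph{full $L^2$--Alexander torsion}. It is defined up to a factor $t^r$, and $\doteq$ denotes equality up to such a factor.

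Our starting point is the main theorem of Liu \cite{Liu-degree}. The torsion is continuous and positive, and its product with a high power of $\max\{1,t\}$ is multiplicatively convex. Moreover, it has a representative with
\[
\tor(N,\phi)(t)\sim
\begin{cases}C(N,\phi)&t\to0+\\ C(N,\phi)\cdot t^{x_N(\phi)}&t\to+\infty\end{cases}
\qquad 1\le C(N,\phi)\le e^{\Vol(N)/6\pi}.
\]
Here $x_N$ is the Thurston norm, and $\Vol(N)$ is the total volume of the hyperbolic JSJ pieces. The degree was also determined by Friedl and L\"uck \cite{FL}. \emph{We always use this normalized representative.} The following facts are known as well.
\begin{enumerate}
\item The value at $t=1$ is $e^{\Vol(N)/6\pi}$. For graph manifolds the torsion equals $\max\{1,t\}^{x_N(\phi)}$ \cite{DFL-torsion,Herrmann}.
\item If $\phi$ is fibered with entropy $h(\phi)$, the torsion equals $\max\{1,t\}^{x_N(\phi)}$ whenever $|\log t|\ge h(\phi)$ \cite{DFL-torsion,Duan-positivity}.
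\item Some non-fibered hyperbolic knots have leading coefficient $1$ \cite{BFH}.
\item For primitive $\phi$, the leading coefficient is the relative $L^2$--torsion of the guts of $\phi$. It is constant on open Thurston cones \cite{Duan-guts}.
\end{enumerate}

This paper determines where the torsion meets the function $\max\{1,t\}^{x_N(\phi)}$, and when the leading coefficient is $1$. For a real class on a hyperbolic $3$-manifold, let $h$ denote Fried's entropy function if the class is fibered (Subsection \ref{Subsec-cones}), and put $h=+\infty$ otherwise. Define
\[
h(N,\phi)=\max\{\,h(\phi|_J): J\text{ is a hyperbolic JSJ piece of }N\,\},
\]
with the value $0$ if there is no such piece. For a primitive fibered class whose fiber has negative Euler characteristic, this is the topological entropy of the monodromy mapping class.

\begin{theorem}\label{main}
For $N$ as above and any $\phi\in H^1(N;\R)$, the following hold.
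\begin{enumerate}
\item The function $\tor(N,\phi)$ is itself multiplicatively convex, and
\[
\tor(N,\phi)(t)\ \ge\ \max\{1,t\}^{x_N(\phi)}\qquad\text{for all }t\in\R_+.
\]
\item Equality holds at $t$ if and only if $|\log t|\ge\frac12\,h(N,\phi)$.
\end{enumerate}
In particular, if $N$ is hyperbolic, then $\phi$ is fibered if and only if equality holds for some $t$.
\end{theorem}

Part (1) is a short deduction from Liu's work, and the content lies in part (2). For a pseudo-Anosov monodromy of stretch factor $\lambda$, it says that the inequality is strict exactly on $(\lambda^{-1/2},\lambda^{1/2})$. This computes the monomiality limit of Ben Aribi \cite{BenAribi}. It also answers the question in \cite{BFH} of whether the torsion detects fiberedness of hyperbolic $3$-manifolds. Duan \cite{Duan-universal} has detected fiberedness using the universal $L^2$--torsion, a finer invariant with values in a weak Whitehead group.

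For knots no hyperbolicity is needed. Write $\tor(K)$ for the torsion of the exterior of $K\subset S^3$ with respect to a generator of $H^1$.

\begin{corollary}\label{knots}
A nontrivial knot $K$ is fibered if and only if $\tor(K)(t)=1$ for some $t$. In that case the entropy of its monodromy equals $-2\log\max\{t:\tor(K)(t)=1\}$.
\end{corollary}

This proves parts (2) and (3) of Conjecture 1.1 in \cite{DFL-flavors}. Part (1) of that conjecture is Liu's theorem on the degree.

Liu asks whether $C(N,\phi)$ measures some volume of the guts \cite[Section 1]{Liu-degree}. Let $\Gamma(\phi)$ be the guts of $\phi$ in the sense of Agol and Zhang \cite{AZ}. This is a sutured manifold, and we define its volume as half the volume of its double along $R_\pm$.

\begin{theorem}\label{main-guts}
If $N$ is hyperbolic and $\phi\in H^1(N;\Z)$ is primitive, then
\[
1\le C(N,\phi)\le e^{\Vol(\Gamma(\phi))/6\pi},
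\]
and $C(N,\phi)=1$ if and only if $\Vol(\Gamma(\phi))=0$.
\end{theorem}

The upper bound follows from the theorems of Liu and Duan by doubling. The new assertion is that positive volume forces $C(N,\phi)>1$. Our proof gives no lower bound in terms of the volume.

\begin{remark}
Convexity between the points $t=e^{\pm h(\phi)/2}$ gives $\Vol(N)\le\frac{3\pi}{2}\,x_N(\phi)\,h(\phi)$ for every fibered class of a closed or cusped hyperbolic $3$-manifold. This is half the constant of Kojima and McShane \cite{KM}. For closed fibers, Rudd \cite{Rudd} has recently improved their constant by another method, and we do not claim to improve on his bound.
\end{remark}

We now outline the proofs. For a fibered class and $t\le1$, the torsion is the Fuglede--Kadison determinant of $1-tA$, where $A$ is the signed transition operator of a Markov partition lifted to the universal cover. No cancellation occurs in the powers of $A$, so their $\ell^2$--norms grow like $\lambda^{n/2}$. The rapid decay property then shows that the determinant is $1$ for $t\le\lambda^{-1/2}$.

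The converse is harder, because a large norm of $A^n$ could come from a very small part of its spectrum. It has three ingredients. First, over a free group this phenomenon is excluded by Sauer's theorem on Novikov--Shubin invariants \cite{Sauer}. Second, a second virtual fibration yields Schottky subgroups that carry almost all the entropy of the flow. Third, every Schottky subgroup can be isolated by a cohomology class of a finite cover which is nonnegative on closed orbits. Taking the leading term with respect to this class bounds the determinant from below by a determinant over a free group. The leading term inequality is due to Duan \cite{Duan-guts}. The idea of studying quasiconvex subgroups attached to faces of fibered cones in finite covers comes from Liu's work on virtual homological spectral radii \cite{Liu-radii}. The new point here is that the subgroup can be prescribed.

Section \ref{Sec-prelim} collects background. Section \ref{Sec-graphs} states the determinant theorem, and Sections \ref{Sec-free}, \ref{Sec-schottky}, and \ref{Sec-local} supply its three ingredients. Theorem \ref{main} and Corollary \ref{knots} are proved in Section \ref{Sec-torsion}, and Theorem \ref{main-guts} in Section \ref{Sec-guts}. Section \ref{Sec-example} gives examples.

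\section{Preliminaries}\label{Sec-prelim}

\subsection{Determinants and torsion}
Let a group $G$ act freely on a set $V$ with finitely many orbits. The bounded equivariant operators on $\ell^2(V)$ form a matrix algebra over $\mathcal N(G)$, with trace $\tr X=\sum_{v\in V/G}\langle X\delta_v,\delta_v\rangle$. We write
\[
\|X\|_p^p=\tr|X|^p,\qquad \Delta_G(X)=\exp\tr\log|X|\in[0,+\infty).
\]
Thus $\Delta_G$ is the regular Fuglede--Kadison determinant. It is multiplicative for products and for block triangular matrices. It is unchanged by induction, and restriction to a subgroup of index $d$ raises it to the power $d$ \cite[Theorem 3.14]{Lueck}. Multiplicativity extends to affiliated operators with $\|X\|_p<\infty$ for some $p>0$ \cite{HS}. For $0<p\le1$, the function $\|\cdot\|_p^p$ is subadditive \cite{FK}.

Let $\kappa(\phi,t)$ be the ring homomorphism $g\mapsto t^{\phi(g)}g$. For $G$ finitely generated and residually finite, and any square matrix $B$ over $\mathbb CG$, the function $t\mapsto\Delta_G(\kappa(\phi,t)B)$ is multiplicatively convex \cite[Theorem 5.1]{Liu-degree}.

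The normalized torsion is the product of the torsions of the JSJ pieces, and passing to a cover of degree $d$ raises it to the power $d$ \cite[Theorem 5.5 and Lemma 5.3]{DFL-torsion}. By \cite{DFL-torsion,DFL-symmetric}, for $s>0$ we have
\begin{equation}\label{symmetry}
\tor(N,\pm s\phi)(t)=\tor(N,\phi)(t^s),\qquad \tor(N,\phi)(t)=t^{x_N(\phi)}\,\tor(N,\phi)(t^{-1}).
\end{equation}

\subsection{Kleinian groups}
By a \emph{lattice} we mean a torsion-free lattice $G<\mathrm{PSL}(2,\mathbb C)$. A \emph{Schottky subgroup} is a nonabelian, free, convex cocompact subgroup. We use the following results, for which \cite{AFW} is a general reference.
\begin{itemize}
\item[(K1)] A finitely generated subgroup $K<G$ is geometrically finite or a virtual fiber subgroup, and it has finitely many conjugacy classes of maximal parabolic subgroups. Hence $K$ is geometrically finite if it is killed by a homomorphism, defined on a finite-index subgroup of $G$, whose image is not virtually cyclic.
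\item[(K2)] Geometrically finite subgroups are separable and are retracts of finite-index subgroups \cite{Agol-VHC,Wise}. Double cosets $KgK'$ of such subgroups are separable \cite{MM}.
\item[(K3)] Every real cohomology class lies in the closure of a fibered cone after passage to a finite cover \cite{Agol-RFRS}.
\item[(K4)] Lattices \cite{CR} and finitely generated free groups \cite{Haagerup} have rapid decay. That is, there is a polynomial $P$ with $\|a\|\le P(n)\|a\|_2$ for every element $a$ of the group algebra supported in the ball of radius $n$.
\end{itemize}

\subsection{Fibered cones}\label{Subsec-cones}
Let $N$ be hyperbolic. The fibered real classes form finitely many open convex cones, and $x_N$ is linear on the closure of each. On such a cone $\mathcal C$ there is a continuous positive function $h$, homogeneous of degree $-1$, which at a primitive class is the logarithm of the stretch factor. It tends to $+\infty$ at $\partial\mathcal C$. Classes in $\overline{\mathcal C}$ are nonnegative on the closed orbits of the suspension flow of any fibration in $\mathcal C$. See \cite{Fried,McMullen}. A class is fibered if and only if its pull-back to a finite cover is, and the two have the same value of $h$. We regard suspension flows as flows on the compact manifold $N$, tangent to the boundary.

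\section{Determinants of graded graphs}\label{Sec-graphs}

\begin{definition}
A \emph{graded $G$--graph} is a directed graph $\X$, with vertex set $V$ and a free $G$--action with finite quotient, in which there is at most one directed path from any vertex to any other. It is equipped with:
\begin{itemize}
\item invariant signs $\varepsilon(a)=\pm1$ on its edges;
\item a homomorphism $\eta:G\to\Z$ and a function $\eta:V\to\Z$, such that $\eta(gv)=\eta(v)+\eta(g)$ and $\eta(a_+)=\eta(a_-)+1$ for every edge $a$ from $a_-$ to $a_+$.
\end{itemize}
Its \emph{growth rate} is the spectral radius of the adjacency matrix of $\X/G$. Its \emph{operator} is given by $A\delta_v=\sum_{a_-=v}\varepsilon(a)\delta_{a_+}$. A \emph{period at $v$} is an element $g\ne1$ such that a directed path leads from $v$ to $gv$.
\end{definition}

By uniqueness of paths, $\|A^n\|_2^2$ is the number of directed paths of length $n$ in $\X/G$. The following theorem is the core of the paper.

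\begin{theorem}\label{threshold}
Let $G$ be a lattice and let $\X$ be a graded $G$--graph of growth rate $\lambda>1$. For $t>0$ we have $\Delta_G(1-tA)\ge1$, with equality if and only if $t\le\lambda^{-1/2}$.
\end{theorem}

We begin with a form of Brown's subharmonicity theorem \cite{Brown}.

\begin{lemma}\label{radial}
Let $F(z)$ be a polynomial whose coefficients are rectangular matrices over $\mathcal N(G)$. Suppose that $D(z)=\Delta_G(F(z)^*F(z))$ depends only on $|z|$, and that $D(0)>0$. Then $D$ is continuous and nondecreasing on $[0,+\infty)$.
\end{lemma}

\begin{proof}
For $\epsilon>0$ put $Z=F^*F+\epsilon$. Since $FZ^{-1}F^*\le1$,
\[
\partial\bar\partial\,\tr\log Z=\tr\bigl(Z^{-1}F'^*(1-FZ^{-1}F^*)F'\bigr)\ge0.
\]
So $\log D$ is a decreasing limit of subharmonic functions, and is subharmonic. A radial subharmonic function is nondecreasing, convex in $\log|z|$, and upper semicontinuous at $0$.
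\end{proof}

A \emph{primitive} of a homomorphism $\psi:G\to\R$ is a function $u:V\to\R$ with $u(gv)=u(v)+\psi(g)$. Let $A_u(z)$ be the operator in which the edge $a$ has weight $\varepsilon(a)z^{u(a_+)-u(a_-)}$. If $u$ is integer valued and $|\zeta|=1$, conjugation by the diagonal unitary $\zeta^u$ is a trace-preserving automorphism taking $A_u(z)$ to $A_u(\zeta z)$. For $u=\eta$ it takes $A$ to $\zeta A$. Lemma \ref{radial} therefore shows, for every graded graph, that
\begin{equation}\label{monotone}
t\mapsto\Delta_G(1-tA)\ \text{ is continuous, nondecreasing, and at least }1.
\end{equation}

The next lemma is a version of \cite[Theorem 3.2]{Duan-guts}.

\begin{lemma}\label{leading}
Let $\psi:G\to\Z$ be nonnegative on all periods. Then $\psi$ has an integer valued primitive $u$ that is nondecreasing along edges. Let $\X_0$ be the subgraph with vertex set $V$ formed by the edges on which $u$ is constant, and let $A_0$ be its operator. Then for $t>0$,
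\[
\Delta_G(1-tA)\ \ge\ \Delta_G(1-tA_0)=\lim_{s\to0+}\Delta_G(1-tA_u(s)).
\]
Let $\Y$ be a component of the preimage of a strongly connected component of $\X_0/G$, with stabilizer $H$ and operator $A_\Y$. Then $\Delta_G(1-tA_0)\ge\Delta_H(1-tA_\Y)$.
\end{lemma}

\begin{proof}
Any integer valued primitive defines edge lengths on $\X/G$ with no negative directed cycle. Adding a shortest-path potential makes all the lengths nonnegative, and this gives $u$. The first assertion is Lemma \ref{radial} for $F(z)=1-tA_u(z)$. The operator $1-tA_0$ is block triangular, with diagonal blocks indexed by the strongly connected components. Each block has determinant at least $1$ by (\ref{monotone}), and one of them is induced from $1-tA_\Y$.
\end{proof}

\begin{lemma}\label{upper}
In the setting of Theorem \ref{threshold}, $\Delta_G(1-tA)=1$ for $t\le\lambda^{-1/2}$.
\end{lemma}

\begin{proof}
The entries of $A^n$ are supported in a ball of radius $O(n)$. By (K4), the spectral radius of $A$ is at most $\lim\|A^n\|_2^{1/n}=\lambda^{1/2}$. The grading gives $\tr A^n=0$ for $n\ge1$. Hence $\log\Delta_G(1-tA)=-\operatorname{Re}\sum_n t^n\tr A^n/n=0$ for $t<\lambda^{-1/2}$. The endpoint follows by continuity.
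\end{proof}

\section{The case of free groups}\label{Sec-free}

\begin{proposition}\label{free}
Let $H$ be a finitely generated free group, and let $\X$ be a graded $H$--graph of growth rate $\lambda$. If $\lambda t^2>1$, then $\Delta_H(1-tA)>1$.
\end{proposition}

\begin{proof}
Suppose that $\Delta_H(1-tA)=1$. By (\ref{monotone}) we may decrease $t$ slightly and assume that it is rational. Then $1-tA$ is an injective matrix over $\Q H$. Sauer's theorem \cite{Sauer} says that such a matrix has positive Novikov--Shubin invariant: the spectral measure of $|1-tA|$ gives mass $O(\epsilon^\alpha)$ to $(0,\epsilon]$ for some $\alpha>0$. Hence $M=\|(1-tA)^{-1}\|_p^p$ is finite for some $p\in(0,1)$.

Fix $n$ and put $X=t^nA^n$. In the algebra of affiliated operators,
\[
1-X=\prod_{\zeta^n=1}(1-\zeta tA),\qquad (1-X)^{-1}=\frac1n\sum_{\zeta^n=1}(1-\zeta tA)^{-1}.
\]
Each $1-\zeta tA$ is the image of $1-tA$ under a trace-preserving automorphism. So $\Delta_H(1-X)=1$, and $Y=X(1-X)^{-1}=(1-X)^{-1}-1$ satisfies
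\[
\|Y\|_p^p\le n^{1-p}M+|V/H|.
\]

For $s>0$, apply Lemma \ref{radial} to the column $F(z)$ with blocks $1-zX$ and $\sqrt s\,X$. Comparing $z=0$ with $z=1$ gives
\[
\Delta_H(1+sX^*X)\le\Delta_H\bigl((1-X)^*(1+sY^*Y)(1-X)\bigr)=\Delta_H(1+sY^*Y).
\]
The integral $\int_0^\infty\log(1+sa^2)\,s^{-1-p/2}\,ds$ is a positive constant times $a^p$. Taking logarithms and integrating therefore yields $\|X\|_p\le\|Y\|_p$.

Finally, (K4) gives a polynomial $P$ with
\[
\|X\|_2^2\le\|X\|^{2-p}\|X\|_p^p\le\bigl(P(n)\|X\|_2\bigr)^{2-p}\bigl(n^{1-p}M+|V/H|\bigr).
\]
So $\|X\|_2$ grows at most polynomially in $n$. This contradicts $\|X\|_2^2\ge(\lambda t^2)^n$.
\end{proof}

\section{Schottky subgroups of large growth}\label{Sec-schottky}

In this section and the next, $G$ is a lattice and $\X$ is a graded $G$--graph.

\begin{proposition}\label{schottky}
Let $\X$ have growth rate $\lambda$, and let $1<\lambda'<\lambda$. There are a vertex $o$, an integer $n\ge1$, and a Schottky subgroup $H<G$, such that at least $(\lambda')^n$ directed paths of length $n$ lead from $o$ to $Ho$.
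\end{proposition}

We will find $H$ in the common kernel of several classes on which the measure of maximal entropy has almost no drift.

\begin{lemma}\label{drift}
Let $\Gamma<G$ be finitely generated and nonabelian. There are a finite-index normal subgroup $G_1\lhd G$ and a homomorphism $\xi:G_1\to\Q^m$, with $m\ge2$, such that for $\Gamma_1=\Gamma\cap G_1$:
\begin{enumerate}
\item $\xi(\Gamma_1)$ spans $\Q^m$;
\item $\xi$ vanishes on the $\Gamma$--invariant classes of $H_1(\Gamma_1;\R)$;
\item $\xi$ is injective on every parabolic subgroup of $\Gamma_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_1,\dots,P_q$ represent the conjugacy classes of maximal parabolic subgroups of $\Gamma$, and let $P_0<\Gamma$ be a loxodromic cyclic subgroup. Choose $\gamma_i\in\Gamma$ so that $P_i$, $\gamma_iP_i\gamma_i^{-1}$, and $\gamma_i^2P_i\gamma_i^{-2}$ have disjoint fixed sets at infinity. By ping-pong, suitable finite-index subgroups of these three groups generate their free product, and it has nonempty domain of discontinuity. By (K1) and (K2), this product is a retract of a finite-index subgroup of $G$. Let $G_1$ be a finite-index normal subgroup contained in the domains of all these retractions. For nontrivial $p\in P_i\cap G_1$, the classes $[p]$, $\gamma_i[p]$, $\gamma_i^2[p]$ are then linearly independent in $H_1(G_1;\Q)$.

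Let $U\subset H_1(G_1;\Q)$ be the span of $\Gamma_1$, and let $I\subset U$ be the subspace of $\Gamma$--invariant vectors. No such $[p]$ lies in $I$, and neither does any $\Gamma$--translate of it. The map $\gamma_0-1$ kills $I$ and has rank at least $2$ on $U$, so $m=\dim U/I\ge2$. Take $\xi$ to be any linear extension of $U\to U/I\cong\Q^m$ to $H_1(G_1;\Q)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{schottky}]
Choose a strongly connected component $\Phi$ of $\X/G$ of spectral radius $\lambda$. Let $o$ be a vertex above $\Phi$, and let $\Gamma$ be the image of $\pi_1(\Phi,o)$ in $G$. Since $\lambda>1$, there are two distinct directed loops of equal length at the base vertex. Their periods do not commute, by uniqueness of paths. So Lemma \ref{drift} applies to $\Gamma$.

Write $\xi=(\xi_1,\dots,\xi_m)$. By (K3) there is a finite-index subgroup $G_2<G_1$ on which $\xi_1$ is a limit of rational fibered classes $\xi_1'$. Put $\xi'=(\xi_1',\xi_2,\dots,\xi_m)$ and $\Gamma_2=\Gamma\cap G_2$. Let $\Phi_2\to\Phi_1\to\Phi$ be the connected finite covers corresponding to $\Gamma_2<\Gamma_1<\Gamma$. They are strongly connected. If $\xi_1'$ is close to $\xi_1$, then $\xi'$ maps $H_1(\Phi_2;\R)$ onto $\R^m$. It is also injective on all parabolic subgroups of $\Gamma_2$, because the maximal ones fall into finitely many conjugacy classes.

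A \emph{circulation} on a finite directed graph is a real $1$--cycle $\mu$ with positive coefficients summing to $1$. Let $\mu(v)$ be the total weight of the edges leaving $v$. The entropy
\[
\mathrm{Ent}(\mu)=\sum_a\mu(a)\log\frac{\mu(a_-)}{\mu(a)}
\]
is continuous in $\mu$. The edge frequencies of the Parry measure form a circulation on $\Phi$ of entropy $\log\lambda$. Its uniform lift $\mu_2$ to $\Phi_2$ has the same entropy. The image of $\mu_2$ in $\Phi_1$ is invariant under deck transformations, so $\xi(\mu_2)=0$. Since $\xi$ is onto on $H_1(\Phi_2;\R)$, the kernel of $\xi'$ tends to that of $\xi$ as $\xi_1'\to\xi_1$. We may thus fix $\xi_1'$ so that $\ker\xi'$ contains a rational circulation $\mu$ with $\mathrm{Ent}(\mu)>\log\lambda'$.

Let $n$ be a large multiple of the denominator of $\mu$. Consider the directed loops at the base vertex of $\Phi_2$ that use each edge $a$ exactly $n\mu(a)$ times. By the BEST theorem on Eulerian circuits \cite[Theorem 5.6.2]{Stanley}, their number is at least
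\[
\frac{\prod_v(n\mu(v)-1)!}{\prod_a(n\mu(a))!}=e^{n\,\mathrm{Ent}(\mu)+O(\log n)}\ge(\lambda')^n.
\]
Let $H$ be generated by their periods at $o$. It is nonabelian, as before, and lies in $\ker\xi'$. So it has infinite index in the surface group $\ker\xi_1'$, and is free. It is geometrically finite by (K1), and it contains no parabolic element. Hence it is a Schottky subgroup.
\end{proof}

\section{Localization at a Schottky subgroup}\label{Sec-local}

\begin{proposition}\label{local}
Let $H<G$ be a Schottky subgroup. There are a finite-index subgroup $G'<G$ containing $H$ and a homomorphism $\psi:G'\to\Z$ vanishing on $H$ with the following property. For every vertex $v$, the periods $g\in G'$ at $v$ satisfy $\psi(g)\ge0$, and those with $\psi(g)=0$ lie in a single conjugate of $H$.
\end{proposition}

We will take $\psi=\eta-\omega$, where $\omega$ extends $\eta|_H$ and counts crossings with a carefully chosen family of walls.

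\subsection{Projection to the convex hull}
Map $V$ equivariantly to $\mathbb H^3$, and send edges to geodesic segments. These segments have bounded length. Let $\mathcal H$ be the convex hull of the limit set $\Lambda(H)$. The nearest point projection $\pi$ to $\mathcal H$ extends continuously to $\partial\mathbb H^3\setminus\Lambda(H)$. Since $\mathcal H/H$ is compact, there is a Lipschitz function $b:\mathcal H\to\R$ with $b(gp)=b(p)+\eta(g)$ for $g\in H$.

\begin{lemma}\label{projection}
There are a constant $c_0$ and a finite union $S\subset V$ of $H$--orbits such that:
\begin{enumerate}
\item $b\pi(v')-b\pi(v)\le n+c_0$ whenever a directed path of length $n$ leads from $v$ to $v'$;
\item if some period at $v$ lies in $H$, then $v\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S_0$ be the set of vertices within distance $R$ of $\mathcal H$. It is a finite union of $H$--orbits. At distance $d$ from $\mathcal H$, the map $\pi$ contracts lengths by a factor at most $1/\cosh d$. So for large $R$, the $H$--invariant function $\delta=\eta-b\pi$ increases by at least $1/2$ along every edge having an endpoint outside $S_0$. Let $c_0$ be the oscillation of $\delta$ on $S_0$. Cutting a directed path at its first and last visits to $S_0$ shows that $\delta$ drops by at most $c_0$ along it. This is (1).

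A period in $H$ gives a bi-infinite directed path along which $\delta$ is periodic. This path must meet $S_0$, and its excursions from $S_0$ have length at most $2c_0$. So (2) holds for the set $S$ of vertices within $2c_0$ edges of $S_0$.
\end{proof}

The elements $g\in G$ with $gS\cap S\ne\emptyset$ form finitely many double cosets of $H$. By (K2), after replacing $G$ with a finite-index subgroup containing $H$, we may assume that $gS\cap S=\emptyset$ for $g\notin H$, and that there is a retraction $r:G\to H$. If a period at $v$ lies in $yHy^{-1}$, then $v\in yS$. Consequently,
\begin{equation}\label{single}
\text{at most one coset $yH$ is such that $yHy^{-1}$ contains a period at $v$.}
\end{equation}

\subsection{A tree and its walls}
We split $G$ following Bieri and Strebel \cite{BS}. Let $s_1,\dots,s_q$ be a basis of $H$, and complete it to a finite generating set of $G$ by elements $a_j\in\ker r$. Each of finitely many defining relators is a product of conjugates $ya_j^{\pm1}y^{-1}$, with $y$ in some ball $B$ of $H$. Put
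\[
L=\langle ya_jy^{-1}:y\in B\rangle,\qquad K_i=\langle ya_jy^{-1}:y,\ s_iy\in B\rangle .
\]
The relators hold in $L$, so $G$ is the multiple HNN extension of $L$ with stable letters $s_i$ and associated subgroups $K_i$, $s_iK_is_i^{-1}$.

Let $T$ be the Bass--Serre tree. It contains the Cayley tree $T_H$ of $H$, and $T/G=T_H/H$ is a rose $\mathcal R$. The map $gL\mapsto r(g)L$ is an $r$--equivariant retraction $T\to T_H$. The edge stabilizers $G_e$ are finitely generated and lie in $\ker r$, so they are geometrically finite by (K1). Define a $G$--invariant $1$--cochain $w$ on $T$ by $w([gL,g'L])=\eta(r(g'))-\eta(r(g))$.

Choose an equivariant map $\beta$ from $V$ to the vertices of $T$. The \emph{wall} $W_e\subset V$ of an edge $e$ of $T$ consists of the vertices $a_-$, where $a$ runs over the edges of $\X$ with $e\subset[\beta(a_-),\beta(a_+)]$. It is a finite union of $G_e$--orbits.

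\begin{lemma}\label{walls}
There are positive integers $k$ and $c$ such that:
\begin{enumerate}
\item if $yT_H\cap y'T_H$ contains $k$ consecutive edges, then $yH=y'H$;
\item if $J$ is an oriented segment in a translate of $T_H$, with first edge $e$ and last edge $e'$, and a directed path of length $n\ge0$ leads from $W_e$ to $W_{e'}$, then $w(J)\le n+c$.
\end{enumerate}
\end{lemma}

\begin{proof}
The limit sets $\Lambda(G_e)$ and $\Lambda(H)$ are disjoint. Indeed, a common point would be conical for $H$, hence not parabolic, hence conical for $G_e$. A ray to it would pass infinitely often near orbits of both groups, and the pigeonhole principle would give a nontrivial element of $G_e\cap H$. This is impossible since $G_e<\ker r$.

Thus $\pi$ has bounded image on the compact set $W_e\cup\Lambda(G_e)$. Fix $p\in\mathcal H$. Since $T_H/H$ is finite, there is a constant $D$ with
\[
\pi(W_e\cup\Lambda(G_e))\subset B(gp,D)\quad\text{whenever $g\in H$ and $gL$ is an endpoint of $e\subset T_H$.}
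\]
For (2) we may assume that $J=[gL,g'L]\subset T_H$, with $g,g'\in H$. Then $w(J)=b(g'p)-b(gp)$, and Lemma \ref{projection} gives $w(J)\le n+c_0+2D\operatorname{Lip}(b)$.

If a nontrivial element fixes such a segment $J$, its fixed points at infinity lie in $\Lambda(G_e)\cap\Lambda(G_{e'})$. Then $d(gp,g'p)\le2D$, which bounds the length of $J$. So there is $k$ such that segments of $T_H$ with $k$ edges have trivial pointwise stabilizer. If $y$ takes such a segment into $T_H$, then $y$ and $r(y)$ agree on it, by the retraction $T\to T_H$. Hence $y=r(y)\in H$, which proves (1).
\end{proof}

\subsection{Marking walls in a finite cover}
Call an ordered pair $(e,e')$ of edges of $T$ \emph{close} if a directed path of length at most $kc$ leads from $W_e$ to $W_{e'}$. There are finitely many $G$--orbits of close pairs. Write $[e,e']$ for the smallest segment containing both edges.

\begin{lemma}\label{marking}
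There is a finite-index subgroup $G'<G$ containing $H$ such that, for every close pair $(e,e')$ of edges of $G'T_H$, the segment $[e,e']$ lies in $G'T_H$ and also in a single translate $yT_H$ with $y\in G$.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_q\subset T_H$ represent the orbits of edges. Choose representatives $(e_i,ge_j)$ for the orbits of those close pairs that lie in no single translate of $T_H$. For each of them, $g\notin G_{e_i}r(g)G_{e_j}$. By (K2) there is a finite-index normal subgroup $G''\lhd G$ with $g\notin G''G_{e_i}r(g)G_{e_j}$ for all these representatives. Put $G_2=(G''\cap\ker r)H$, a subgroup of finite index.

Suppose that both edges of some translate $y(e_i,ge_j)$ lie in $G_2T_H$. Then $y\in G_2g_1$ and $yg\in G_2g_2$ for some $g_1\in G_{e_i}$ and $g_2\in G_{e_j}$. So $g_1gg_2^{-1}$ lies in $G_2$, and its image under $r$ is $r(g)$. It therefore lies in $G''r(g)$, contrary to the choice of $G''$. Hence every close pair in $G_2T_H$ lies in a single translate of $T_H$.

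Let $m$ bound the length of $[e,e']$ over all close pairs. The finite graph $T/G_2$ contains the rose $\mathcal R=T_H/H$. The cover of $T/G_2$ corresponding to $\pi_1(\mathcal R)$ is $\mathcal R$ with trees attached. By M.~Hall's theorem, the $m$--neighborhood of $\mathcal R$ in it embeds in a finite cover $\Theta$ of $T/G_2$. So a non-backtracking path in $\Theta$ of length at most $m$, with both ends in $\mathcal R$, stays in $\mathcal R$. Let $G'$ be the preimage of $\pi_1(\Theta)$ under $G_2\to\pi_1(T/G_2)$. Then $T/G'=\Theta$, and $G'T_H$ is the preimage of $\mathcal R\subset\Theta$.

For a close pair in $G'T_H$, the segment $[e,e']$ lies in some $yT_H$. It thus projects without backtracking to $T/G$, and hence to $\Theta$. Its image stays in $\mathcal R$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Call the edges of $G'T_H$ \emph{marked}. The cochain that equals $w$ on marked edges and $0$ elsewhere is $G'$--invariant. It defines a homomorphism $\omega:G'\to\Z$ with $\omega|_H=\eta|_H$. Put $\psi=\eta-\omega$.

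Let $g\in G'$ be a period at $v$. It determines a directed path $(v_n)_{n\in\Z}$ with $v_0=v$ and $v_{n+\eta(g)}=gv_n$. If $g$ fixes a vertex of $T$, or if its axis has no marked edge, then $\psi(g)=\eta(g)>0$.

Otherwise, orient the axis $\ell$ by the translation $g$. For an edge $e\subset\ell$, let $n(e)$ be the least $n$ such that $\beta(v_{n+1})$ lies on the positive side of $e$. Then $v_{n(e)}\in W_e$, the function $n(e)$ is nondecreasing along $\ell$, and $n(ge)=n(e)+\eta(g)$. List the marked edges of $\ell$ in order as $(f_j)_{j\in\Z}$. Say that there is a \emph{gap} at $j$ if $n(f_{j+1})-n(f_j)>c$. The gaps cut the list into \emph{runs}.

By Lemma \ref{marking}, successive edges of a run are adjacent in $T$. Any $k+1$ or fewer successive edges of a run begin and end with a close pair, so they lie in a translate of $T_H$. Applying Lemma \ref{walls}(1) to overlapping strings shows that each whole run lies in one translate of $T_H$.

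Suppose that there is a gap. Then the runs are finite, and a run from $f_i$ to $f_j$ has weight at most $n(f_j)-n(f_i)+c$ by Lemma \ref{walls}(2). It is followed by a gap, so its weight is less than $n(f_{j+1})-n(f_i)$. Summing over one period gives $\omega(g)<\eta(g)$.

If there is no gap, then $\ell$ is entirely marked and lies in some $yT_H$. It also lies in $gyT_H$, so $g\in yHy^{-1}$ by Lemma \ref{walls}(1). Then $\omega(g)=\eta(r(g))=\eta(y^{-1}gy)=\eta(g)$. Thus $\psi(g)\ge0$ always, and equality forces $g$ into a conjugate of $H$. By (\ref{single}), this conjugate depends only on $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{threshold}]
By (\ref{monotone}) and Lemma \ref{upper}, it remains to treat $t>\lambda^{-1/2}$. Choose $\lambda'\in(1,\lambda)$ with $\lambda't^2>1$. Take $o$, $n$, $H$ from Proposition \ref{schottky}, and then $G'$, $\psi$ from Proposition \ref{local}. Apply Lemma \ref{leading} to $G'$ and $\psi$, with $\Y$ the component containing $o$.

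The stabilizer $H'$ of $\Y$ is finitely generated. It is generated by periods at $o$ on which $\psi$ vanishes, so it lies in a conjugate of $H$ and is free. All directed paths from $o$ to $Ho$ lie in $\Y$, so $\Y$ has growth rate at least $\lambda'$. By Proposition \ref{free},
\[
\Delta_G(1-tA)^{[G:G']}=\Delta_{G'}(1-tA)\ge\Delta_{H'}(1-tA_\Y)>1.\qedhere
\]
\end{proof}

\section{The torsion of $3$-manifolds}\label{Sec-torsion}

\subsection{Two presentations}
In this subsection $N$ is hyperbolic and $G=\pi_1(N)$.

\begin{lemma}\label{matrix}
There is a square matrix $B$ over $\Z G$ with $\tor(N,\phi)(t)\doteq\Delta_G(\kappa(\phi,t)B)$ for all $\phi\in H^1(N;\R)$.
\end{lemma}

\begin{proof}
Use a CW model with one $0$--cell, and with one $3$--cell if $N$ is closed and none otherwise. The entries of $\partial_1$ generate the augmentation ideal as a left ideal. In the closed case, the entries of $\partial_3$ generate it as a right ideal, by Poincar\'e duality. Fix a nontrivial $g\in[G,G]$, and add two cancelling pairs of $1$-- and $2$--cells. Elementary changes of basis, which do not affect the torsion, now make $g-1$ an entry of $\partial_1$ and, in the closed case, of $\partial_3$. Delete the corresponding column and row of $\partial_2$ to obtain $B$. By \cite[Lemma 3.2]{DFL-torsion}, the torsion is $\Delta_G(\kappa(\phi,t)B)$ divided by a power of $\Delta_G(\kappa(\phi,t)(g-1))$. The latter equals $1$, since $\phi(g)=0$ and $g$ has infinite order.
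\end{proof}

Let $\eta$ be a primitive fibered class, with fiber $F$ and pseudo-Anosov monodromy $f$. A Markov partition for $f$ defines a \emph{Markov graph} $\X$. Its vertices are the lifted rectangles in the lifts of $F$ to $\widetilde N$. There is an edge from one rectangle to another whenever the flow carries the first across the second in the next fiber.

\begin{lemma}\label{markov}
For a suitable partition and suitable signs, $\X$ is a graded $G$--graph of growth rate $e^{h(\eta)}$. Moreover, there are $g_1,\dots,g_l\in G$ with $\eta(g_i)>0$, and exponents $\epsilon_i=\pm1$, such that for every class $\phi$ with primitive $u$,
\[
\tor(N,\phi)(t)\doteq\Delta_G(1-A_u(t))\cdot\prod_{i=1}^l\max\{1,t^{\phi(g_i)}\}^{\epsilon_i},
\]
provided that the determinant is positive for all $t$.
\end{lemma}

\begin{proof}
Remove the interior singular points of the invariant foliations from $F$. We use the following output of \cite[Sections 3 and 4]{BH}. There is a train track $\theta$, which is a spine of the punctured surface, and a map $\bar f:\theta\to\theta$ representing $f$, which takes switches to switches and train paths to train paths. The branches are real or infinitesimal. The real branches correspond to the rectangles of a Markov partition, with the same transitions and with Perron root $e^{h(\eta)}$. Infinitesimal branches map into infinitesimal branches, and the nonzero irreducible blocks of their transition matrix are permutation matrices.

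The complementary regions of $\theta$ in $F$ are discs with at least three cusps and peripheral annuli with at least one cusp. So train paths lift to embedded paths in $\widetilde F$ \cite[Section 1.1]{PH}. In particular, the $n$-th image of a lifted branch crosses any lifted branch at most once. This is the uniqueness of directed paths in $\X$. Orient the branches, and let the signs record the directions of the crossings.

The union of $\theta$ and its complementary discs is a CW model of $F$. Extend $\bar f$ to it so that it permutes the $2$--cells at the chain level. The mapping torus is homotopy equivalent to $N$, and the equivalence is simple because the Whitehead group of $G$ vanishes. Its twisted chain complex is the mapping cone of $1-M_*$, where $M_j$ is the twisted chain map of $\bar f$ on $j$--cells. Filtering by skeleta shows that the torsion is
\[
\Delta_G(1-M_1)\,\Delta_G(1-M_0)^{-1}\,\Delta_G(1-M_2)^{-1}.
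\]
Put each $M_j$ in block triangular form. The real branches give the block $A_u(t)$. Every other nonzero diagonal block is a single cycle, with some period $g_i$, and contributes $\Delta_G(1\pm t^{\phi(g_i)}g_i)=\max\{1,t^{\phi(g_i)}\}$.
\end{proof}

\subsection{The equality case}

\begin{proof}[Proof of Theorem \ref{main}]
The normalized torsion is multiplicative over JSJ pieces, and its degree is additive. The theorem is known for graph manifolds, so we may assume that $N$ is hyperbolic. Put $E(\phi)=\log\tor(N,\phi)(e^{-1})$. By (\ref{symmetry}),
\begin{equation}\label{excess}
\log\tor(N,\phi)(t)=E\bigl(|\log t|\,\phi\bigr)+x_N(\phi)\log\max\{1,t\}.
\end{equation}

Let $\rho(\phi)=\log\Delta_G(\kappa(\phi,e)B)$, with $B$ as in Lemma \ref{matrix}. This function is finite, by Liu's theorem. It is convex on each affine line, by \cite[Theorem 5.1]{Liu-degree} applied to twists of $B$. So $\rho$ is convex and continuous on $H^1(N;\R)$, and $\tor(N,\phi)$ is multiplicatively convex. Also
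\[
2E(\phi)=\rho(\phi)+\rho(-\phi)-x_N(\phi).
\]
Hence $E$ is continuous, and it is convex on every convex cone on which $x_N$ is linear. As $s\to+\infty$, the convex function $E(s\phi)$ tends to the finite limit $\log C(N,\phi)\ge0$, so it is nonincreasing. Thus $0\le E\le E(0)$, and part (1) follows.

By (\ref{excess}), part (2) is equivalent to the claim that
\begin{equation}\label{claim}
E(\phi)=0\iff\phi\text{ is fibered and }h(\phi)\le2.
\end{equation}
First let $\phi=s\eta$, with $s>0$ and $\eta$ primitive and fibered. By Lemma \ref{markov} and (\ref{monotone}), we have $\tor(N,\eta)(t)=\Delta_G(1-tA)$ for $t\le1$. By Theorem \ref{threshold}, $E(s\eta)=0$ if and only if $s\ge h(\eta)/2$. So (\ref{claim}) holds on rational fibered rays. The implication $\Leftarrow$ follows in general, by continuity of $E$ and $h$.

Conversely, suppose that $E(\phi)=0$. Both sides of (\ref{claim}) are unaffected by finite covers, so by (K3) we may assume that $\phi\in\overline{\mathcal C}$ for a fibered cone $\mathcal C$. For $\alpha\in\mathcal C$, the function $s\mapsto E(\phi+s\alpha)$ is convex and bounded on $[0,+\infty)$, hence nonincreasing. So $E$ vanishes on the open set $\phi+\mathcal C\subset\mathcal C$. Therefore $h\le2$ at the rational points of this set, and these accumulate at $\phi$. Since $h\to+\infty$ at $\partial\mathcal C$, we conclude that $\phi\in\mathcal C$ and $h(\phi)\le2$.
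\end{proof}

\begin{proof}[Proof of Corollary \ref{knots}]
Let $N$ be the exterior of $K$, and let $\phi$ generate $H^1(N;\Z)$. The class $\phi$ is fibered if and only if it is fibered on every JSJ piece \cite[Theorem 4.2]{EN}. In that case the entropy of the monodromy is $h(N,\phi)$. Since $x_N(\phi)>0$, Theorem \ref{main} reduces the corollary to the following statement: if $\phi$ is fibered on all hyperbolic pieces, then it is fibered on all pieces.

The pieces form a rooted tree, and the outer torus of each piece $J$ bounds a knot exterior $N_J\supset J$. The restriction of $\phi$ to $N_J$ is $w_J$ times a generator, with $w_J=\pm1$ at the root. Suppose that $w_J\ne0$. If $J$ is Seifert fibered, then it is a torus knot exterior, a cable space, or a composing space \cite{Budney}. Its regular fiber is homologous in $N_J$ to a nonzero multiple of the meridian, so $\phi|_J$ is fibered. If $J$ is hyperbolic, then $\phi|_J$ is fibered by assumption. A fibered class is nonzero on every boundary torus, so $w_{J'}\ne0$ for each child $J'$ of $J$. Induction completes the proof.
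\end{proof}

\section{The leading coefficient}\label{Sec-guts}

\begin{proposition}\label{geodesic}
Let $Q$ be a hyperbolic $3$-manifold, and let $\Sigma\subset Q$ be an embedded, oriented, totally geodesic surface whose boundary curves are coherently oriented on each boundary torus. Suppose that its dual class $\phi$ is nonzero. Then $C(Q,\phi)>1$.
\end{proposition}

\begin{proof}
After passing to a finite cover, we may assume that $\phi$ lies in the closure of a fibered cone. Take the Markov graph $\X$ of a primitive class in that cone. Its periods are represented by closed orbits of the flow, so $\phi$ is nonnegative on them. Take $u$ and $\X_0$ from Lemma \ref{leading}, applied to $\phi$. By Lemmas \ref{leading} and \ref{markov},
\[
C(Q,\phi)=\Delta_G(1-A_0),\qquad G=\pi_1(Q).
\]
By Theorem \ref{threshold}, it suffices to show that $\X_0$ has growth rate greater than $1$. Suppose it does not. Then every strongly connected component of $\X_0/G$ that has an edge is a single cycle.

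Call the components of the preimage of $\Sigma$ in $\widetilde Q$ \emph{planes}, and let $T$ be the dual tree. Let $\nu:\widetilde Q\to\Z$ be constant on complementary regions, and increase by $1$ across each plane in the positive direction. Give each plane the value on its negative side, called its \emph{level}. Then $\nu(gy)=\nu(y)+\phi(g)$. We note:
\begin{itemize}
\item[($*$)] A loxodromic element preserves at most one plane. Any nontrivial element preserves at most one plane of each level.
\end{itemize}
Indeed, the axis of a loxodromic element lies in every plane that it preserves. The planes preserved by a parabolic element pass through its fixed point. The planes through that point are parallel and coherently oriented, so they have distinct levels.

Every forward orbit in $\widetilde Q$ has an itinerary, which is a directed ray in $\X$. By compactness, $\nu$ along the orbit differs from $u$ along the itinerary by a uniformly bounded amount. So there is a constant $c$ such that $\nu$ never drops by more than $c$ along a forward orbit. Call the orbit \emph{escaping} if $\nu\to+\infty$ along it. A non-escaping orbit has an itinerary that eventually lies in $\X_0$, and is thus eventually periodic. It therefore lies on the stable leaf of a lifted closed orbit, possibly in the boundary, whose period belongs to $\ker\phi$. There are countably many such leaves.

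For a point $y$ with escaping orbit, let $U(y)$ be the component of $\{\nu>0\}$ in which the orbit eventually stays. Orbits on one stable leaf remain a bounded distance apart in forward time, so $U(y)$ depends only on the stable leaf of $y$. Moreover, $U(gy)=gU(y)$ for $g\in\ker\phi$.

We claim that $U$ is constant on the escaping points of any nonsingular open unstable segment $I$ in a lifted fiber. All but countably many points of $I$ are escaping. Let $Z\subset I$ be the closed set of points near which $U$ is not constant. An escaping point is not in $Z$. Indeed, its orbit reaches a region where $\nu>c$, all nearby orbits reach the same region, and they stay in $\{\nu>0\}$ afterwards. So $Z$ is countable, and if it is nonempty it has an isolated point $z$.

Near $z$, the function $U$ takes constant values $U^+\ne U^-$ on the two sides of $z$. The point $z$ lies on the stable leaf of a lifted closed orbit. A suitable nonzero power $g\in\ker\phi$ of the period preserves the stable half-leaf through $z$ and both of its sides. It takes each stable leaf meeting $I$ near $z$ to one meeting $I$ on the same side and nearer to $z$. Hence $gU^\pm=U^\pm$. The components $U^\pm$ correspond to disjoint subtrees of $T$, so $g$ fixes the segment joining these subtrees. The first and last edges of that segment are distinct planes of level $0$. This contradicts ($*$). So $Z$ is empty, and the claim follows.

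Thus $U$ is constant on the escaping orbits in every product neighborhood of the orbit space. Escaping orbits are dense, and the nonsingular part of the orbit space is connected. So $U$ takes a single value $U_0$, which is invariant under $\ker\phi$. Choose a plane of level $-1$ and a loxodromic element $g$ preserving it. Then $g\in\ker\phi$, so $g$ fixes the segment of $T$ from this plane to $U_0$. That segment contains a plane of level $0$, which again contradicts ($*$).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-guts}]
The guts $\Gamma(\phi)$ are obtained by cutting $N$ along a maximal family of disjoint, non-parallel, norm-minimizing surfaces dual to $\phi$, decomposing along product annuli and discs, and discarding the products. We use two theorems of Duan \cite[Theorems 1.1 and 1.2]{Duan-guts}:
\[
C(N,\phi)=\tor(\Gamma(\phi),R_-),\qquad C(Q,\alpha)=\tor(Q\backslash\!\backslash\Sigma,\Sigma_-).
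\]
The second holds for every norm-minimizing surface $\Sigma$ dual to an integral class $\alpha$. The guts of $-\phi$ are those of $\phi$ with $R_\pm$ exchanged, and $C(N,-\phi)=C(N,\phi)$. Hence
\[
C(N,\phi)^2=\prod_M\tor(M,R_-)\,\tor(M,R_+),
\]
where $M$ runs over the components of $\Gamma(\phi)$.

Each $M$ is taut, has no essential product annuli or discs, and is horizontally prime. If it contains a non-product annulus, then its boundary consists of tori \cite[Section 3]{AZ}; see also \cite{Huang}. Since $N$ is hyperbolic, there are two possibilities.

The first is that $M$ is a solid torus or a thickened torus, with $R_\pm$ consisting of incompressible annuli. Then $M$ has volume $0$. Since $M$ and $R_\pm$ have trivial $L^2$--torsion, $\tor(M,R_\pm)=1$.

The second is that $M$, pared along its sutures, is acylindrical. By Thurston's hyperbolization theorem, its double $Q_M$ along $R_\pm$ is hyperbolic, and $\Sigma=R_+\cup R_-$ is totally geodesic in it. With the sutured orientation, $\Sigma$ has coherently oriented boundary, and it is norm-minimizing because $M$ is taut \cite[Section 3]{Gabai}. Its dual class $\alpha_M$ is nonzero. Thus $\tor(M,R_-)\,\tor(M,R_+)=C(Q_M,\alpha_M)$. Proposition \ref{geodesic} and Liu's upper bound give
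\[
1<C(Q_M,\alpha_M)\le e^{2\Vol(M)/6\pi}.
\]
Multiplying over the components proves the theorem.
\end{proof}

\section{Examples}\label{Sec-example}

The figure-eight knot has Thurston norm $1$ and stretch factor $(3+\sqrt5)/2$. By Theorem \ref{main},
\[
\tor(\mathbf 4_1)(t)=\max\{1,t\}\iff t\le\frac{\sqrt5-1}{2}\ \text{ or }\ t\ge\frac{\sqrt5+1}{2}.
\]
So its monomiality limit is the golden ratio. The range recorded for it in \cite{BenAribi} is $(1,(3+\sqrt5)/2]$.

The knot $\mathbf 5_2$ is hyperbolic and not fibered. It also has Thurston norm $1$ and leading coefficient $1$ \cite{BFH}. Its torsion has the same asymptotes as that of $\mathbf 4_1$, but stays strictly above them for every $t$.

More generally, for a class of a hyperbolic $3$-manifold with $C(N,\phi)=1$, the torsion is eventually monomial exactly when $\phi$ is fibered. If $\phi\ne0$ and $C(N,\phi)>1$, then $\phi$ is not fibered, but we have not decided whether the torsion can equal $C(N,\phi)$ for all small $t$.

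\end{document}
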